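\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\A}{\mathbb A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Local-Global Principles for Linkage and Licci Ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{13C40, 14M06, 14M10, 14R10}

\begin{abstract}
We compare linkage in a polynomial ring over an infinite field with
linkage in its local rings. We prove that an unmixed ideal is licci as
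soon as all its localizations are. In particular, every smooth
subvariety of $\A^n$, of any dimension and codimension, is in the
linkage class of a complete intersection. Fewer than $2n(n+1)$ links
suffice, whatever the degree. As a consequence, all smooth subvarieties
of $\A^n$ of a given codimension arise from one perfect ideal of that
codimension by substituting polynomials for the variables. More
generally, the even linkage classes of subschemes of $\A^n$ with
finitely many non-licci points correspond bijectively to finite
collections of local classes. On an arbitrary smooth affine variety, two
locally licci subschemes are evenly linked if and only if they are
fibers of a locally licci family over the affine line.
\end{abstract}

\maketitle

\section{Introduction}

Two ideals $I$ and $J$ of height $c$ in a Noetherian ring are
\emph{directly linked} if each is the annihilator of the other modulo a
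regular sequence of length $c$ lying in both. Chains of direct links
divide the ideals into \emph{linkage classes}, and chains of even length
divide them into \emph{even linkage classes}. The members of the linkage
class of a complete intersection are called \emph{licci}.

In a polynomial ring $S=k[x_1,\ldots,x_n]$ this definition gives three
theories. One may link by forms, by arbitrary polynomials, or by elements
of a localization of $S$. Huneke, Migliore, Nagel and Ulrich \cite{HMNU}
point out that the classes may depend on which links are allowed. They
show that the local and homogeneous theories do behave differently. In a
local ring, general links take a licci ideal to a complete intersection
\cite{HU2}, whereas homogeneous links of least degree may never do so.
Their examples were carried further by Keyton \cite{Ke}, and Boocher
\cite{B} showed that the graded Betti numbers do not determine whether an
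ideal is licci. For monomial ideals of finite colength the different
notions of licci agree \cite{HU3}.

Almost all known criteria for an ideal to be licci are local or graded.
For an arbitrary unmixed ideal of $S$ this leaves a basic question:
\emph{if the ideal is licci at every point, is it licci?} The local
procedure does not answer it. General links move a subscheme away from a
given point, but they create new components elsewhere. In projective
space the answer is no, already for two skew lines \cite{R}. It is also
no on general smooth affine varieties. In $S$ it is yes in height two, by
the classical argument with a Hilbert--Burch matrix (cf.\ \cite{PS}).
Also, by a theorem of Mohan Kumar \cite{MK}, a local complete
intersection $I$ with $I/I^2$ free and $\hgt I\geq \dim S/I+2$ is itself
a complete intersection. We know of no general result in height three or
more, even for smooth varieties.

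We answer the question affirmatively in every height, for $k$ infinite
(Theorem~\ref{main}). Thus \emph{every smooth subvariety of affine space
is licci}, with no condition on its dimension or its normal bundle. The
number of links needed is less than $2n(n+1)$, independently of the
degree. This uniformity yields a structure theorem. For each $n$ and $c$
there is a single perfect ideal of height $c$ that specializes to the
ideal of every smooth subvariety of codimension $c$ in $\A^n$
(Corollary~\ref{universal}).

The last two sections go beyond the licci class. In Section 4 we replace
$\A^n$ by any smooth affine variety. There we prove that, for locally
licci subschemes, even linkage is the same relation as deformation over
the affine line (Theorem~\ref{homotopy}). In Section 5 we return to
$\A^n$ and allow singularities that are not licci. If there are finitely
many, their local even linkage classes form a complete invariant of the
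global class, and they can be prescribed arbitrarily
(Theorem~\ref{classification}). This applies, for instance, to all
reduced curves. Except in Corollary~\ref{hyperplane}, the links we
construct are not homogeneous.

The plan of the proof is borrowed from the solution of Serre's problem on
projective modules \cite{Q,Su}. Lemma~\ref{lines} plays the role of
Horrocks' theorem \cite{Ho}. Lemma~\ref{shear} is modeled on Quillen's
patching theorem, in the form given by Vaserstein (see \cite{La}). The
passage to smooth varieties follows Lindel \cite{Li}, and homotopies over
the affine line have a related use in the theory of Euler classes
\cite{BS}. The local input is the generic linkage of Huneke and Ulrich
\cite{HU1,HU2}. Patching is possible for linkage because an ideal of
$R[t]$ containing an element $s\in R$ is unchanged by the substitution
$t\mapsto t+sy$. The substitution therefore preserves its whole linkage
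class. Background on linkage can be found in \cite{PS,Mi}.

\section{Moving Links}

In this section we fix our conventions and describe several ways of
transporting a chain of links from one ring to another.

Throughout, $k$ is an infinite field and $c\geq2$ is a fixed integer.
(In height one, the unmixed ideals of a polynomial ring are principal.)
The letters $A$, $B$, $R$ denote regular domains essentially of finite
type over $k$, and $S=k[x_1,\ldots,x_n]$. ``Almost all'' means all but
finitely many. If $I\subset R[t]$ is an ideal and $f$ is an element of an
$R$-algebra, then $I(f)$ is the ideal generated by the image of $I$ under
$t\mapsto f$.

It is convenient to admit the unit ideal, with height $\infty$. We call
an ideal \emph{unmixed} if all its associated primes have height $c$, and
\emph{perfect} if in addition its quotient ring is Cohen--Macaulay. A
\emph{complete intersection} is an ideal of height at least $c$ generated
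by $c$ elements. The unit ideal has all three properties.

We often use \emph{coset avoidance} \cite[Theorem 124]{Ka}: if
$(f)+\fb$ is contained in none of finitely many given primes, then some
element of $f+\fb$ lies in none of them. It shows that a complete
intersection has generators $\alpha_1,\ldots,\alpha_c$ with
$\hgt(\alpha_1,\ldots,\alpha_i)\geq i$ for all $i$. We call these
\emph{regular generators}. For a proper ideal they form a regular
sequence.

Ideals $I$ and $J$ are \emph{linked by} a complete intersection $\fa$ if
$\fa:I=J$ and $\fa:J=I$. They are then unmixed. Conversely, an unmixed
ideal $I$ containing $\fa$ is linked to $\fa:I$, and this link is perfect
if $I$ is \cite{PS}. We write $I\sim J$ if $I$ and $J$ are joined by a
chain of links of even length. Let $\ell(I)$ be the least length of a
chain from $I$ to the unit ideal. Thus $\ell(I)\leq1$ exactly when $I$ is
a complete intersection. We say that $I$ is \emph{licci} if
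$\ell(I)<\infty$, and \emph{locally licci} if $I_\p$ is licci for every
prime $\p$. Locally licci ideals are perfect. The unit ideal is linked to
itself, so a chain ending there can be lengthened at will.

\begin{remark}
Admitting the unit ideal does not change the linkage classes, or the even
classes, of proper ideals. A proper ideal linked to the unit ideal is a
complete intersection. Two proper complete intersections $\fa$ and $\fb$
are joined through proper ideals by replacing their regular generators,
one at a time, with general elements of $\fa\cap\fb$. Here one uses that
complete intersections $(g_1,\ldots,g_{c-1},a)$ and
$(g_1,\ldots,g_{c-1},b)$ are linked by $(g_1,\ldots,g_{c-1},ab)$. The
case $a=b$ allows us to change the parity of the chain.
\end{remark}

The first lemma is standard.

\begin{lemma}\label{base}
Let $I$ and $J$ be linked by $\fa$ in $A$.
\begin{enumerate}[\rm(a)]
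\item If $A\to B$ is flat, then $IB$ and $JB$ are linked by $\fa B$.
\item If $A=R[y]$, then $I(a)$ and $J(a)$ are linked by $\fa(a)$ in $R$
for almost all $a\in k$.
\item If $I$ is perfect and $A\to B$ is any map with $\hgt\fa B\geq c$,
then $IB$ and $JB$ are perfect and linked by $\fa B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is clear. For (b), generators $f_1,\ldots,f_m$ of $I$ give an
exact sequence
$$0\to A/J\to(A/\fa)^m\to C\to0.$$
A prime contains at most one of the elements $y-a$. Hence for almost all
$a$, the element $y-a$ is a nonzerodivisor on $A/\fa$ and on $C$. Then
$\hgt\fa(a)\geq c$ and $\fa(a):I(a)=J(a)$. Now exchange $I$ and $J$.

For (c) we may assume that $A\to B$ is a local map of local rings and
that $\fa$ is proper. The modules $A/I$, $A/J$ and $A/\fa$ have free
resolutions of length at most $c$. By the acyclicity lemma these remain
acyclic over $B$. So $IB$ and $JB$ are perfect, and the map
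$$\Ext^c_A(A/I,A)\to\Ext^c_A(A/\fa,A)\cong A/\fa$$
commutes with the base change. Its image is $(\fa:I)/\fa$, whence
$\fa B:IB=JB$. Again exchange $I$ and $J$.
\end{proof}

\begin{lemma}\label{extend}
Let $I\subset A$ be unmixed and let $T\subset A$ be a multiplicative set.
Every chain of links in $A_T$ starting at $I_T$ is the localization of a
chain in $A$ starting at $I$.
\end{lemma}

\begin{proof}
It suffices to treat one link, by a complete intersection
$\fa\subset I_T$. Choose regular generators $f_1,\ldots,f_c$ of $\fa$
lying in $I$, and set $K_i=(f_1,\ldots,f_i)A_T\cap A$. We choose elements
$$g_i\in f_i+(K_{i-1}\cap I)$$
successively, each outside the minimal primes of $(g_1,\ldots,g_{i-1})$.
Note that then $(g_1,\ldots,g_i)A_T=(f_1,\ldots,f_i)A_T$.

To see that the choice is possible, let $P$ be such a minimal prime. Its
height is at most $i-1$. If $P\cap T=\emptyset$, then $f_i\notin P$. If
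$P$ meets $T$, then $P$ does not contain $K_{i-1}$. Otherwise it would be
minimal over $K_{i-1}$, whereas $T$ consists of nonzerodivisors modulo
$K_{i-1}$. Nor does $P$ contain $I$. So coset avoidance applies. The
ideal $(g_1,\ldots,g_c)$ is a complete intersection in $I$ that localizes
to $\fa$.
\end{proof}

Let $N(I)$ be the set of primes $\p$ such that $I_\p$ is not licci. By
Lemma~\ref{extend},
\begin{equation}\label{locus}
N(I)=\bigcap_J V(J),
\end{equation}
where $J$ runs over the linkage class of $I$. Finitely many $J$ suffice.
The lemma also shows that the sets $\{\p\mid\ell(I_\p)\leq r\}$ are open.
Hence the numbers $\ell(I_\p)$ are bounded if $I$ is locally licci.

We next recall the \emph{generic chain} $L_0,L_1,\ldots$ of a perfect
ideal $I\subset A$. Put $A_0=A$ and $L_0=I$. Given $L_j\subset A_j$,
choose generators $f_1,\ldots,f_m$ of $L_j$ and a $c\times m$ matrix
$(X_{il})$ of new variables. Set
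$$A_{j+1}=A_j[X_{il}],\qquad
\fa_{j+1}=\Big(\sum_lX_{il}f_l\ \Big|\ 1\leq i\leq c\Big),\qquad
L_{j+1}=\fa_{j+1}:L_jA_{j+1}.$$
The ideal $\fa_{j+1}$ is a complete intersection. Indeed, $L_j$ has
height at least $c$, and the generators of $\fa_{j+1}$ become variables
when any $f_l$ is inverted. The next lemma is in essence due to Huneke
and Ulrich \cite{HU1,HU2}. We include the proof because we will refine
it.

\begin{lemma}\label{generic}
Let $I\subset A$ be perfect, with generic chain $L_j\subset A_j$.
\begin{enumerate}[\rm(a)]
\item If $A\to B$ is a map with $\hgt IB\geq c$, then every chain of
length $r$ starting at $IB$ is obtained from the generic chain by an
$A$-algebra map $A_r\to B$.
\item For a prime $\p$ of $A$, one has $\ell(I_\p)\leq r$ if and only if
$L_r\not\subset\p A_r$.
\end{enumerate}
Moreover, the licci property descends along flat local maps.
\end{lemma}

\begin{proof}
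For (a), suppose that $L_j$ specializes to the $j$th ideal of the chain.
Write generators of the next complete intersection in terms of the images
of the $f_l$, send the $X_{il}$ to the coefficients, and apply
Lemma~\ref{base}(c).

Suppose that $B$ is local, that its maximal ideal contracts to $\p$, and
that $\ell(IB)\leq r$. Then (a) gives $L_rB=B$, so
$L_r\not\subset\p A_r$. This proves one half of (b). Since perfection
descends along flat local maps, it also reduces the last assertion to the
other half.

For that half we specialize the rows of the matrices, one after another,
to vectors over $k$. Suppose that the first $j$ matrices have produced a
chain $I=I_0,\ldots,I_j$. The rows of the next matrix give $k$-linear
combinations $\alpha_1,\ldots,\alpha_c$ of generators of $I_j$. Since $k$
is infinite, in choosing the $i$th row we may impose both of the
following conditions:
\begin{enumerate}[\rm(i)]
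\item $\alpha_i$ avoids finitely many given primes not containing $I_j$;
\item finitely many given nonzero polynomials in the remaining variables,
with coefficients in extension fields of $k$, stay nonzero.
\end{enumerate}
In (i) we take the minimal primes of $(\alpha_1,\ldots,\alpha_{i-1})$.
Then the $\alpha_i$ generate a complete intersection, and $L_{j+1}$
specializes to the link $I_{j+1}$. In (ii) we take the residue modulo
$\p$ of an element of $L_r\setminus\p A_r$. Then $I_r\not\subset\p$.
\end{proof}

Because $c\geq2$, general links can avoid a whole line as well as a
point.

\begin{lemma}\label{lines}
Let $I\subset R[t]$ be perfect, and let $\p_1,\ldots,\p_e$ be primes of
$R$ with $I\not\subset\p_\nu R[t]$. Assume that $\ell(I_P)\leq r$ for all
primes $P$ lying over one of the $\p_\nu$. Then there is a chain of
length $r$ from $I$ to an ideal $J$ contained in no prime lying over one
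of the $\p_\nu$. The chain can be chosen so that the following hold.
\begin{enumerate}[\rm(a)]
\item If $I$ contains a monic polynomial, then
$J\cap R\not\subset\p_\nu$ for all $\nu$.
\item If $\hgt I(0)\geq c$, then $\hgt\fa(0)\geq c$ for every complete
intersection $\fa$ used in the chain.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Sigma$ be the finite set of primes that contain $I$ and lie over
some $\p_\nu$. We specialize a generic chain as in the last proof, using
(ii) to ensure that $J=I_r$ lies in no member of $\Sigma$. At the step
from $I_j$ to $I_{j+1}$ we make two more requirements of type (i). First,
$\alpha_1$ avoids the primes $\p_\nu R[t]$. This is possible for $j=0$ by
assumption, and for $j>0$ because $I_j$ contains the previous
$\alpha_1$. Only finitely many primes over the $\p_\nu$ then contain
$\alpha_1$. Second, $\alpha_2$ avoids those among them that do not
contain $I_j$.

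Now a prime over some $\p_\nu$ that contains $I_{j+1}$ contains
$\alpha_1$ and $\alpha_2$, and hence contains $I_j$. By induction it
belongs to $\Sigma$. So no such prime contains $J$.

For (b), let $\alpha_i$ also avoid the primes $(\q,t)$, where $\q$ is
minimal over $(\alpha_1(0),\ldots,\alpha_{i-1}(0))$. They do not contain
$I_j$, since $\hgt I_j(0)\geq c$ by induction.

For (a), we choose the generators in the generic chain with some care.
Suppose that $L_j$ contains a polynomial in $t$ whose leading coefficient
is a monomial in the variables $X$. This is true for $j=0$. Multiply it
by a high power of $t$ and adjoin it to a generating set as $f_1$, so
that $f_1$ has larger degree in $t$ than the other generators. Then the
leading coefficient of $\sum_lX_{1l}f_l\in L_{j+1}$ is again a monomial.
By (ii) we may keep all these monomials nonzero. Then $J$ contains a
monic polynomial, and $R[t]/J$ is a finite $R$-module with zero fiber at
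each $\p_\nu$. By Nakayama's lemma its annihilator $J\cap R$ lies in no
$\p_\nu$.
\end{proof}

\section{Licci Ideals in Polynomial Rings}

In this section we prove that locally licci ideals of $S$ are licci. We
begin with the patching argument.

Let $I\subset R[t]$ be unmixed. For $s\in R$, let $\delta(s)$ be the
least length of an even chain joining $I(t)$ and $I(t+sy)$ in $R[t,y]$.
If there is no such chain, put $\delta(s)=\infty$. Set
$$Q(I)=\{s\in R\mid\delta(s)<\infty\}.$$

\begin{lemma}\label{shear}
With this notation the following hold.
\begin{enumerate}[\rm(a)]
\item If a chain of length $r$ joins $I$ to $J$, then $\delta(s)\leq2r$
for all $s\in J\cap R$.
\item For $b,s,s'\in R$ one has $\delta(s+s')\leq\delta(s)+\delta(s')$
and $\delta(bs)\leq2\delta(s)$. In particular, $Q(I)$ is an ideal.
\item If $s\in Q(I)$, then for almost all $a\in k$ an even chain of
length $\delta(s)$ joins $I$ to $I((1-s)t+sa)$ in $R[t]$.
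\end{enumerate}
\end{lemma}

\begin{proof}
(a) The maps $R[t]\to R[t,y]$ given by $t\mapsto t$ and $t\mapsto t+sy$
are flat. They yield chains of length $r$ from $I(t)$ to $J(t)$ and from
$I(t+sy)$ to $J(t+sy)$. The ideals $J(t)$ and $J(t+sy)$ both contain $s$
and agree modulo $s$, so they are equal.

(b) Fix a shortest even chain from $I(t)$ to $I(t+sy)$. The automorphism
$t\mapsto t+s'y$ turns it into a chain from $I(t+s'y)$ to
$I(t+(s+s')y)$. This gives the first inequality. For the second, apply
the two flat maps $R[t,y]\to R[t,y,z]$ given by
$$(t,y)\mapsto(t,\,by+z)\qquad\text{and}\qquad(t,y)\mapsto(t+bsy,\,z).$$
We obtain chains from $I(t)$ and from $I(t+bsy)$ to the same ideal
$I(t+bsy+sz)$. Join them and specialize $z$ to a general element of $k$,
using Lemma~\ref{base}(b). The two ends do not involve $z$, so they are
unchanged.

(c) Apply the automorphism $y\mapsto y-t$ and then specialize $y$ to $a$.
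\end{proof}

\begin{prop}\label{monic}
Let $d=\dim R$. Let $I\subset R[t]$ be an ideal that contains a monic
polynomial and satisfies $\ell(I_P)\leq r$ for all primes $P$. Then for
almost all $a\in k$, an even chain of length at most $4r(d+1)$ joins $I$
to $I(a)R[t]$, and $\ell(I(a)_\p)\leq r$ for all primes $\p$ of $R$.
\end{prop}

\begin{proof}
We construct ideals $J_0,\ldots,J_d$, each joined to $I$ by a chain of
length $r$, together with elements $s_i\in J_i\cap R$. Given
$s_0,\ldots,s_{i-1}$, apply Lemma~\ref{lines}(a) to the minimal primes of
$(s_0,\ldots,s_{i-1})$. It gives an ideal $J_i$ such that $J_i\cap R$
contains an element $s_i$ outside all these primes.

The ideal $(s_0,\ldots,s_d)$ has height greater than $d$, so
$1=\sum b_is_i$ for some $b_i\in R$. By Lemma~\ref{shear}(a) and (b),
$\delta(1)\leq4r(d+1)$. Lemma~\ref{shear}(c) with $s=1$ now gives the
first claim. For almost all $a$, the ideal $I(a)$ is joined to each
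$J_i(a)$ by a chain of length $r$, and $s_i\in J_i(a)$. Every prime of
$R$ misses some $s_i$, which gives the second claim.
\end{proof}

\begin{thm}\label{main}
Let $I$ be an unmixed ideal of $S=k[x_1,\ldots,x_n]$. Then $I$ is licci
if and only if $I_\m$ is licci for every maximal ideal $\m$. More
precisely,
$$\ell(I)\leq2n(n+1)\cdot\max_\m\ell(I_\m).$$
\end{thm}

\begin{proof}
A licci ideal is locally licci, so we only need to prove the inequality
when $I$ is locally licci. Then $r=\max_\m\ell(I_\m)$ is finite. We use
induction on $n$. If $n<c$, then $I=S$. Otherwise, after a linear change
of variables, $I$ contains a polynomial that is monic in $t=x_n$ over
$R=k[x_1,\ldots,x_{n-1}]$. For general $a$, Proposition~\ref{monic} and
the induction hypothesis give
$$\ell(I)\leq4rn+\ell(I(a))\leq4rn+2r(n-1)n=2rn(n+1).\qedhere$$
\end{proof}

\begin{cor}\label{smooth}
Every local complete intersection of pure codimension in $\A^n$ is licci.
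In particular, every smooth subvariety is licci. A complete intersection
can be reached in fewer than $2n(n+1)$ links.
\end{cor}

\begin{proof}
Here $\ell(I_\m)\leq1$ for all $\m$.
\end{proof}

In the same way, any local criterion for being licci becomes a global
one. For example, by \cite{W} every Gorenstein subscheme of pure
codimension three in $\A^n$ is licci.

Since the bound in Corollary~\ref{smooth} does not depend on the degree,
it leads to a structure theorem.

\begin{cor}\label{universal}
Fix $c\leq n$. There is a perfect ideal $L$ of height $c$ in a polynomial
ring $k[X_1,\ldots,X_M]$ with the following property. The ideal of any
local complete intersection of pure codimension $c$ in $\A^n$ is obtained
from $L$ by substituting elements of $S$ for the $X_i$.
\end{cor}

\begin{proof}
Let $L=L_r$ in a generic chain of the unit ideal of $k$, where
$r=2n(n+1)$. By Theorem~\ref{main}, each ideal in question is the end of
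a chain of length $r$ starting at the unit ideal of $S$. Apply
Lemma~\ref{generic}(a).
\end{proof}

In projective space there are obstructions to being licci. They can all
be moved into a hyperplane.

\begin{cor}\label{hyperplane}
Let $I\subset k[x_0,\ldots,x_n]$ be a homogeneous unmixed ideal of height
$c\leq n$ that defines a local complete intersection in $\mathbb P^n$.
Then at most $2n(n+1)$ homogeneous links take $I$ to an ideal containing
a power of $x_0$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{main} to the dehomogenization of $I$. It gives a chain
of homogeneous links from $I_{x_0}$ to the unit ideal. We extend this
chain as in Lemma~\ref{extend}, with the $f_i$ homogeneous. Take
$g_i=x_0^Mf_i+h_i$, where $M\gg0$ and $h_i$ is a general form of the same
degree in $K_{i-1}\cap I$. This works because the primes to be avoided
are homogeneous and different from $(x_0,\ldots,x_n)$.
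\end{proof}

\section{Linkage in Families}

In this section the ambient space is any smooth affine variety. The cycle
of a complete intersection is rationally equivalent to zero, so a link
changes the sign of the class of a subscheme in the Chow group. Hence a
subscheme with nonzero class is not licci, and Theorem~\ref{main} does
not extend literally. We show instead that the even linkage class is
constant in families over the affine line.

We use Gabber's presentation lemma, in the following form
\cite[Theorem 3.1.1]{CHK}.

\begin{lemma}\label{gabber}
Let $Y$ be a smooth irreducible affine variety of dimension $d\geq1$ over
$k$, let $Z\subsetneq Y$ be closed, and let $y\in Y$. Then there are an
open neighborhood $U$ of $y$, an open set $V\subset\A^{d-1}$, and an
\'etale map $\varphi:U\to V\times\A^1$ with the following properties. The
map $\varphi$ embeds $Z\cap U$ as a closed subscheme $Z'$, the scheme
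$Z'$ is finite over $V$, and $\varphi^{-1}(Z')=Z\cap U$.
\end{lemma}

\begin{thm}\label{invariance}
Let $R$ be a smooth domain of finite type over $k$, and let
$I\subset R[t]$ be locally licci. Then $I\sim I(b)R[t]$ for every
$b\in k$ with $\hgt I(b)\geq c$.
\end{thm}

\begin{proof}
We first show that $Q(I)=R$. We may assume that $\dim R\geq1$, since
otherwise $I$ is the unit ideal. Fix a maximal ideal $\m$ of $R$. As
$c\geq2$, we have $I\cap R\neq0$. Apply Lemma~\ref{gabber} to
$Z=V(I\cap R)$ and the point $\m$. Let $\Gamma\subset U\times\A^1$ be the
subscheme defined by $I$, and put
$$\Phi=\varphi\times1:U\times\A^1\to V\times\A^1\times\A^1.$$

The map $\Phi|_\Gamma$ is unramified, and it is a closed immersion on
$\Gamma_{\rm red}$. So it is universally closed and universally
injective, and therefore a closed immersion \cite[Tag 04XV]{St}. Call its
image $\Gamma'$. The \'etale map $\Phi^{-1}(\Gamma')\to\Gamma'$ is
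injective, because its source is supported on $(Z\cap U)\times\A^1$. It
has a section with image $\Gamma$, and a section of an \'etale map is an
open immersion. Thus $\Phi^{-1}(\Gamma')=\Gamma$. By the descent
statement of Lemma~\ref{generic}, $\Gamma'$ is locally licci.

Let $O$ be the local ring of $V$ at the image of $\m$, and let
$I'\subset O[u,t]$ be the ideal of $\Gamma'$. Since $Z'$ is finite over
$V$, the ideal $I'$ contains a monic polynomial $f(u)\in O[u]$. For
almost all $a\in k$, the element $f(a)$ is a unit of $O$. So
Proposition~\ref{monic}, applied to the ring $O[t]$ and the variable $u$,
shows that $I'$ is licci. By flat base change $IR_\m[t]$ is licci. By
Lemma~\ref{extend}, some ideal in the linkage class of $I$ meets
$R\setminus\m$. Hence $Q(I)\not\subset\m$ by Lemma~\ref{shear}(a).

We have shown that $Q(I)=R$. Lemma~\ref{shear}(c) now gives an even chain
from $I$ to $KR[t]$, where $K=I(a)$ for a general $a$. It remains to
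prove that $I(b)\sim K$. We may assume that $b=0$.

The chain need not specialize at $t=0$, so we modify it. Each complete
intersection $\fa$ used in it satisfies $\hgt\fa(0)\geq c-1$. Let
$\p_1,\ldots,\p_e$ be the primes of height $c-1$ that contain one of the
ideals $\fa(0)$. Apply Lemma~\ref{lines}(b) to these primes, with $r$
large and even. We obtain $J\sim I$, and Lemma~\ref{base}(c) shows that
$J(0)\sim I(0)$. A minimal prime of $J$ contracts to a prime of $R$ of
height at least $c-1$ that is different from every $\p_\nu$. It follows
that $J\cap R\not\subset\p_\nu$. As $\hgt K\geq c$, we can choose a
nonzero element $h\in(J\cap R)\cap K$ outside all the $\p_\nu$.

Consider the combined chain from $J$ through $I$ to $KR[t]$, and the map
$R[t]\to R[y]$ given by $t\mapsto hy$. Every complete intersection $\fa$
in this chain satisfies $\hgt\fa(hy)\geq c$. Indeed, the map is an
isomorphism after inverting $h$. A prime containing both $\fa(hy)$ and
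$h$ contains $\fa(0)+(h)$, which has height at least $c$ by the choice of
$h$. Thus Lemma~\ref{base}(c) gives $J(hy)\sim KR[y]$. But
$J(hy)=J(0)R[y]$, because $h\in J$. Specializing $y$ to a general
constant, we get $J(0)\sim K$.
\end{proof}

\begin{thm}\label{homotopy}
Let $R$ be a smooth domain of finite type over $k$, and let
$I,J\subset R$ be locally licci. Then $I$ and $J$ are evenly linked if
and only if there is a locally licci ideal $\cI\subset R[t]$ with
$\cI(0)=I$ and $\cI(1)=J$.
\end{thm}

\begin{proof}
If $\cI$ exists, then $IR[t]\sim\cI\sim JR[t]$ by
Theorem~\ref{invariance}. So $I\sim J$ by Lemma~\ref{base}(b).

Conversely, take an even chain from $I$ to $J$. Going back and forth
along one link gives a chain of the same length from $I$ to itself. We
construct a chain $IR[t]=\cI_0,\cI_1,\ldots$ that specializes to the
chain from $I$ to itself at $t=0$, and to the chain from $I$ to $J$ at
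$t=1$. Its last term will be the required ideal.

Suppose that $\cI_j$ has been found. Choose $\alpha_i,\beta_i\in\cI_j$
such that the $\alpha_i(0)$ and the $\beta_i(1)$ are regular generators
of the next complete intersections in the two chains. We pick
$$\gamma_i\in(1-t)\alpha_i+t\beta_i+t(1-t)\cI_j$$
successively, each outside the minimal primes of
$(\gamma_1,\ldots,\gamma_{i-1})$. Such a prime has height at most $i-1$.
It does not contain $t$, since
$(t,\alpha_1(0),\ldots,\alpha_{i-1}(0))$ has height at least $i$.
Likewise it contains neither $1-t$ nor $\cI_j$. So coset avoidance
applies. By Lemma~\ref{base}(c), the ideal
$\cI_{j+1}=(\gamma_1,\ldots,\gamma_c):\cI_j$ has the correct
specializations.
\end{proof}

In particular, in a flat family over $\A^1$ of local complete
intersections of codimension $c$ in a smooth affine variety, the fibers
over all $k$-points are evenly linked.

\begin{cor}\label{extended}
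Let $R$ be a smooth domain of finite type over $k$. Every locally licci
ideal of $R[x_1,\ldots,x_n]$ is evenly linked to an ideal extended from
$R$. If $\dim R<c$, it is licci.
\end{cor}

\begin{proof}
Apply Theorem~\ref{invariance} to one variable at a time, with $b$
general. The resulting ideals are locally licci by the descent statement
of Lemma~\ref{generic}. If $\dim R<c$, the only unmixed ideal of $R$ is
the unit ideal.
\end{proof}

\section{Even Linkage Classes in $\A^n$}

In this section we consider ideals of $S$ that are not locally licci. We
show that the even linkage class is determined along the non-licci locus,
provided that this locus is small.

Let $Z\subset\A^n$ be closed. We say that $I$ and $J$ are \emph{evenly
linked near $Z$} if $I_\tau\sim J_\tau$ for some nonzero $\tau\in S$ with
no zeros on $Z$. For a morphism $\Phi:\A^n\to\A^n$, we write $\Phi^*I$
for the ideal of the scheme-theoretic preimage of $V(I)$.

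\begin{lemma}\label{sweep}
Let $Z$ and $D$ be disjoint closed subsets of $\A^n$ with
$\dim Z\leq c-2$ and $\dim D\leq n-c$. Let $I_1,\ldots,I_e$ be unmixed
ideals with $N(I_i)\subset Z\cup D$. Then there is a morphism
$\Phi:\A^n\to\A^n$ whose image misses $D$, such that for each $i$:
\begin{enumerate}[\rm(a)]
\item $\Phi^*I_i$ is unmixed and $N(\Phi^*I_i)\subset Z$;
\item $\Phi^*I_i$ and $I_i$ are evenly linked near $Z$;
\item $\Phi^*I_i\sim I_i$ if $N(I_i)\subset Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ be a linear subspace, possibly zero, such that $D$ is stable
under translation by $W$. We use descending induction on $\dim W$. If $D$
is empty, as it must be when $\dim W>n-c$, take the identity for $\Phi$.

Otherwise choose a general vector $v\in k^n\setminus W$. Write $S=R[t]$,
where $R$ is generated by the linear forms vanishing on $v$, and $t$ is a
linear form with $t(v)=1$ and $t|_W=0$. Let $\pi:\A^n\to\Spec R$ be the
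projection. Since $v$ is general, each $I_i$ contains a monic polynomial,
and $Z$ and $D$ are finite over $\Spec R$. The scalar multiples of
differences between a point of $D$ and a point of $Z$ form a set of
dimension at most $\dim D+\dim Z+1<n$. So $v$ lies outside this set.
Hence $\pi(Z)$ and $\pi(D)$ are disjoint closed sets.

We claim that $V(Q(I_i))\subset\pi(N(I_i))$. Let $\p\notin\pi(N(I_i))$.
Every maximal ideal of $R_\p[t]$ containing $I_i$ lies over $\p$, so
$I_iR_\p[t]$ is locally licci. By Lemma~\ref{lines}(a) it is licci. Now
Lemmas~\ref{extend} and \ref{shear}(a) give $Q(I_i)\not\subset\p$, as
claimed.

We may therefore write $Q(I_i)=Q_i'Q_i''$ with $V(Q_i')\subset\pi(Z)$ and
$V(Q_i'')\subset\pi(D)$. Here $Q_i''=R$ if $N(I_i)\subset Z$. Choose
$s\in\bigcap_iQ_i'$ equal to $0$ on $\pi(Z)$ and to $1$ on $\pi(D)$.
Choose a nonzero $\tau_i\in Q_i''$ equal to $1$ on $\pi(Z)$, taking
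$\tau_i=1$ if $Q_i''=R$. For a general $a\in k$, let
$\Psi:\A^n\to\A^n$ be the morphism over $\Spec R$ given by
$$t\mapsto(1-s)t+sa.$$
Since $\tau_is\in Q(I_i)$, we have $s\in Q(I_iR_{\tau_i}[t])$. By
Lemma~\ref{shear}(c), the ideals $\Psi^*I_i$ and $I_i$ are evenly linked
in $S_{\tau_i}$.

The substitution defining $\Psi$ is the flat map $t\mapsto(1-s)t+sy$
followed by a general specialization of $y$. By Lemma~\ref{base}, it
preserves any finite set of links prescribed in advance. Thus $\Psi^*I_i$
is unmixed, and \eqref{locus} gives
$N(\Psi^*I_i)\subset\Psi^{-1}(N(I_i))$.

By the choice of $s$ we have $\Psi^{-1}(Z)=Z$. The set $D'=\Psi^{-1}(D)$
is the union of the lines with direction $v$ through $D\cap\{t=a\}$. So
$D'$ is disjoint from $Z$, has dimension at most $n-c$, and is stable
under translation by $W+kv$. The induction hypothesis, applied to $Z$,
$D'$ and the ideals $\Psi^*I_i$, gives a morphism $\Phi'$. Take
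$\Phi=\Psi\circ\Phi'$.
\end{proof}

\begin{thm}\label{near}
Let $I,J\subset S$ be unmixed ideals that are licci at every prime
outside a closed set $Z$ of dimension at most $c-2$. Then $I$ and $J$ are
evenly linked if and only if they are evenly linked near $Z$.
\end{thm}

\begin{proof}
Suppose that $I_\tau\sim J_\tau$, where $\tau$ has no zeros on $Z$. By
Lemma~\ref{extend} we may replace $I$ by an evenly linked ideal and
assume that $I_\tau=J_\tau$. Then $I$ and $J$ agree outside
$D=V(\tau)\cap V(IJ)$. This set is disjoint from $Z$ and has dimension at
most $n-c$. Apply Lemma~\ref{sweep} to the two ideals. Since the image of
$\Phi$ misses $D$, we obtain $I\sim\Phi^*I=\Phi^*J\sim J$. The converse
is clear.
\end{proof}

When $Z$ is finite, its points can be treated separately. Let $\cL(S)$ be
the set of even linkage classes of unmixed ideals $I\subset S$ with
$N(I)$ finite. For a maximal ideal $\m$, let $\cL(S_\m)$ be the set of
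even linkage classes of unmixed ideals of $S_\m$ that are licci at every
nonmaximal prime.

\begin{thm}\label{classification}
Localization is a bijection from $\cL(S)$ to the set of those elements of
$\prod_\m\cL(S_\m)$ for which almost all components are the licci class.
\end{thm}

\begin{proof}
Fix a nonempty finite set $Z=\{\m_1,\ldots,\m_e\}$ of maximal ideals.
After a general linear change of variables, the ideals
$\m_i\cap k[x_1]=(h_i)$ are distinct. We first observe that if $I$ is
unmixed and $N(I)\subset V(h)$ for some $0\neq h\in k[x_1]$, then $I$ is
evenly linked to an ideal containing a power of $h$. Indeed, $I_h$ is
licci by Corollary~\ref{extended} with $R=k[x_1]_h$, and
Lemma~\ref{extend} applies.

To prove surjectivity, take a class in each $\cL(S_{\m_i})$. Let $I_i$ be
the contraction to $S$ of one of its members. Then $I_i$ is unmixed, and
$N(I_i)\setminus\{\m_i\}$ is closed of dimension at most $n-c$. By
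Lemma~\ref{sweep} we can arrange that $N(I_i)\subset\{\m_i\}$ without
changing the class at $\m_i$. By the observation we can also arrange that
$I_i$ contains a power of $h_i$. The $I_i$ are now pairwise comaximal.
Their intersection has the prescribed class at each $\m_i$ and is licci
at all other primes.

To prove injectivity, let $I$ and $J$ be licci outside $Z$, with
$I_{\m_i}\sim J_{\m_i}$ for all $i$. By the observation we may assume
that both ideals contain $(h_1\cdots h_e)^M$ for some $M\geq 1$. They are
then the products of the unmixed ideals $I_i=I+(h_i^M)$ and
$J_i=J+(h_i^M)$, respectively. By Lemma~\ref{extend}, for each $i$ there
is an even chain in $S$ from $I_i$ to an ideal that agrees with $J_i$ at
$\m_i$. Repeating a link if necessary, we may assume that these chains
have the same length $r>0$. Let $\fa_{i1},\ldots,\fa_{ir}$ be the
complete intersections used in the $i$th chain.

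We move the $i$th chain by the automorphism
$$x_1\mapsto x_1,\qquad x_l\mapsto x_l+v_lh_i^M\quad(2\leq l\leq n),$$
where the $v_l\in k$ are general. It fixes $I_i$, $J_i$ and $\m_i$, since
they contain $h_i^M$. For $j\neq i$, the translates of a geometric point
over $\m_j$, as the $v_l$ vary, are dense in a hyperplane. No ideal
$\fa_{i\nu}$ vanishes on a hyperplane, because $c\geq2$. So we may assume
that $\fa_{i\nu}\not\subset\m_j$ whenever $j\neq i$. Then all ideals in
the $i$th chain become the unit ideal at $\m_j$.

Now pass to the semilocal ring $S_T$, where
$T=S\setminus\bigcup_i\m_i$. The product $\prod_i\fa_{i\nu}S_T$ agrees
with $\fa_{i\nu}$ at $\m_i$. It has height at least $c$ and is locally
generated by $c$ elements. Since $S_T$ is semilocal, it is a complete
intersection. The colon relations can be checked locally, so the termwise
product of our chains is an even chain from $I_T$ to $J_T$. By
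Lemma~\ref{extend}, $I$ and $J$ are evenly linked near $Z$.
Theorem~\ref{near} completes the proof.
\end{proof}

\begin{cor}
Two reduced subschemes of pure codimension $c$ in $\A^n$ with isolated
singularities are evenly linked if and only if they are evenly linked
locally at each singular point of either one. In particular, the
homogeneous ideals of two smooth projective varieties are evenly linked
by arbitrary regular sequences in $S$ if and only if they are evenly
linked in the local ring at the vertex.
\end{cor}

\begin{remark}
We do not know whether the condition $\dim Z\leq c-2$ can be removed from
Theorem~\ref{near}. It is used only to find a projection that separates
$Z$ from $D$. Nor do we know whether the quadratic bound in
Corollary~\ref{smooth} can be replaced by a linear one.
\end{remark}

\begin{thebibliography}{HMNU}

\bibitem[B]{B} A. Boocher, \emph{Betti tables and the licci property},
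arXiv:2607.17383.

\bibitem[BS]{BS} S. M. Bhatwadekar and R. Sridharan, \emph{Projective
generation of curves in polynomial extensions of an affine domain and a
question of Nori}, Invent. Math. \textbf{133} (1998), 161--192.

\bibitem[CHK]{CHK} J.-L. Colliot-Th\'el\`ene, R. Hoobler and B. Kahn,
\emph{The Bloch--Ogus--Gabber theorem}, Algebraic $K$-theory (Toronto,
1996), Fields Inst. Commun. \textbf{16}, Amer. Math. Soc., 1997, 31--94.

\bibitem[Ho]{Ho} G. Horrocks, \emph{Projective modules over an extension
of a local ring}, Proc. London Math. Soc. \textbf{14} (1964), 714--718.

\bibitem[HMNU]{HMNU} C. Huneke, J. Migliore, U. Nagel and B. Ulrich,
\emph{Minimal homogeneous liaison and licci ideals}, Algebra, geometry
and their interactions, Contemp. Math. \textbf{448}, Amer. Math. Soc.,
2007, 129--139.

\bibitem[HU1]{HU1} C. Huneke and B. Ulrich, \emph{The structure of
linkage}, Ann. of Math. \textbf{126} (1987), 277--334.

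\bibitem[HU2]{HU2} C. Huneke and B. Ulrich, \emph{Algebraic linkage},
Duke Math. J. \textbf{56} (1988), 415--429.

\bibitem[HU3]{HU3} C. Huneke and B. Ulrich, \emph{Liaison of monomial
ideals}, Bull. London Math. Soc. \textbf{39} (2007), 384--392.

\bibitem[Ka]{Ka} I. Kaplansky, \emph{Commutative Rings}, revised edition,
University of Chicago Press, 1974.

\bibitem[Ke]{Ke} J. Keyton, \emph{Homogeneous liaison and the
sequentially bounded licci property}, arXiv:1908.00676.

\bibitem[La]{La} T. Y. Lam, \emph{Serre's Problem on Projective Modules},
Springer, 2006.

\bibitem[Li]{Li} H. Lindel, \emph{On the Bass--Quillen conjecture
concerning projective modules over polynomial rings}, Invent. Math.
\textbf{65} (1981), 319--323.

\bibitem[Mi]{Mi} J. Migliore, \emph{Introduction to Liaison Theory and
Deficiency Modules}, Progr. Math. \textbf{165}, Birkh\"auser, 1998.

\bibitem[MK]{MK} N. Mohan Kumar, \emph{On two conjectures about
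polynomial rings}, Invent. Math. \textbf{46} (1978), 225--236.

\bibitem[PS]{PS} C. Peskine and L. Szpiro, \emph{Liaison des vari\'et\'es
alg\'ebriques. I}, Invent. Math. \textbf{26} (1974), 271--302.

\bibitem[Q]{Q} D. Quillen, \emph{Projective modules over polynomial
rings}, Invent. Math. \textbf{36} (1976), 167--171.

\bibitem[R]{R} A. P. Rao, \emph{Liaison among curves in $\mathbb P^3$},
Invent. Math. \textbf{50} (1979), 205--217.

\bibitem[St]{St} The Stacks Project Authors, \emph{The Stacks Project},
stacks.math.columbia.edu.

\bibitem[Su]{Su} A. A. Suslin, \emph{Projective modules over polynomial
rings are free}, Dokl. Akad. Nauk SSSR \textbf{229} (1976), 1063--1066.

\bibitem[W]{W} J. Watanabe, \emph{A note on Gorenstein rings of embedding
codimension three}, Nagoya Math. J. \textbf{50} (1973), 227--232.

\end{thebibliography}

\end{document}
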